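# Antipodal points on flat tori in the 3-sphere: a short proof by degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kitagawa's formula builds every flat torus in $S^3$ from two closed spherical curves with disjoint ranges of geodesic curvature. Enomoto, Kitagawa and Umehara proved that the torus has extrinsic diameter $\pi$ if the curves satisfy a topological condition. We give a short proof of this theorem that works for any two closed regular curves, with no condition on their topology or curvature. It uses only the Umlaufsatz and the Brouwer degree.

## 1. Introduction

### Setting

Let $S^3$ be the group of unit quaternions, and let $S^2$ be the unit sphere in $\mathbb R^3=\operatorname{span}(i,j,k)$. The map $q\mapsto(qkq^{-1},\,qiq^{-1})$ is a double covering of the unit tangent bundle of $S^2$, and it identifies $q$ with $-q$.

A *closed regular curve* is a smooth periodic map $\gamma:\mathbb R\to S^2$ whose derivative never vanishes. It has a smooth *lift* $c:\mathbb R\to S^3$, unique up to sign, defined by
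$$
ckc^{-1}=\gamma,\qquad cic^{-1}=\gamma'/|\gamma'|. \tag{1}
$$
For two closed regular curves $\gamma_1,\gamma_2$ with lifts $c_1,c_2$, put
$$
f_{\gamma_1,\gamma_2}(s_1,s_2)=c_1(0)^{-1}\,c_1(s_1)\,c_2(s_2)^{-1}\,c_2(0). \tag{2}
$$
This is the map studied in [EKU], where $i,j,k$ are written $e_1,e_2,e_3$. Orientation-preserving reparametrizations of the curves change its image only by a congruence.

Kitagawa [K1] proved that (2) is an immersed flat torus when the geodesic curvatures satisfy $\min\kappa_1>\max\kappa_2$. He also proved that every immersed flat torus in $S^3$ arises in this way, up to congruence.

### Known results

The *diameter conjecture* says that every immersed flat torus in $S^3$ has extrinsic diameter $\pi$, that is, its image contains two antipodal points. It implies the rigidity of the Clifford tori among isometric immersions [EKW]. It was proved for embedded tori in [K2] (see also [EKW]), and for tori whose mean curvature does not change sign in [KU].

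The main theorem of Enomoto, Kitagawa and Umehara is the following. A curve is *generic* if all its self-intersections are transversal double points. A *shell* is a simple loop of the curve that closes up at such a point. It is *positive* or *negative* according as the region with corner angle less than $\pi$ lies on its left or its right.

> **Theorem B of [EKU].** Let $\gamma_1,\gamma_2$ be generic closed regular curves with $\min\kappa_1>\mu>\max\kappa_2$ for some $\mu>0$. Suppose that either
>
> (a) one of the curves has an even number of double points, or
>
> (b) both have an odd number, $\gamma_1$ has a negative shell, and $\gamma_2$ has a positive shell.
>
> Then $f_{\gamma_1,\gamma_2}$ has extrinsic diameter $\pi$.

The strongest result I know of is in the December 2026 preprint [R], which announces a proof of the full conjecture and deduces the rigidity of the Clifford tori.

### What is proved here

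**Theorem 1.** *For any two closed regular curves $\gamma_1,\gamma_2$ in $S^2$, the image of $f_{\gamma_1,\gamma_2}$ contains two antipodal points.*

This is Theorem B with genericity, the curvature inequality and conditions (a), (b) all removed. In particular, $f_{\gamma_1,\gamma_2}$ need not be an immersion. Together with Kitagawa's representation theorem, it gives the full conjecture.

**Corollary 2.** *Every immersed flat torus in $S^3$ has extrinsic diameter $\pi$.*

Priority for Corollary 2 belongs to [R]. The contribution of this note is the short proof in Section 2, which also shows that curvature plays no role. It relies on two textbook facts and on no result from the papers above.

**Umlaufsatz** ([H]; [dC, §4-5]). Let $\beta:[a,b]\to\mathbb R^2$ be a smooth regular arc, injective on $[a,b)$, with $\beta(a)=\beta(b)$. Suppose that the angle from $\beta'(b)$ to $\beta'(a)$ is $\varepsilon\in(-\pi,\pi)$. Then the tangent of $\beta$ turns through the total angle $\pm2\pi-\varepsilon$.

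**Degree** ([M, §5]). Let $F:M\to S^3$ be a smooth map from a closed oriented $3$-manifold. The sum of the signs of the Jacobian of $F$ over the preimage of a regular value depends only on the homotopy class of $F$. It is denoted by $\deg F$.

## 2. The proof

Most of the argument concerns a single closed regular curve $\gamma$, with period $l$ and lift $c$. Since $c(s+l)=\pm c(s)$, the lift has period $2l$. Hence the *difference set*
$$
D=\{\,c(s)^{-1}c(t): s,t\in\mathbb R\,\}\subset S^3
$$
is compact and path connected. It contains $1$ and is invariant under inversion. We shall show that $D$ meets one particular path from $k$ to $-1$, and then that it meets all of them.

We need two formulas. Conjugation by $e^{uk}=\cos u+k\sin u$ fixes $k$ and rotates the $(i,j)$-plane through the angle $2u$:
$$
e^{uk}\,i\,e^{-uk}=i\cos2u+j\sin2u,\qquad e^{uk}\,j\,e^{-uk}=-i\sin2u+j\cos2u. \tag{3}
$$
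Next, let $\omega=c^{-1}c'$, which takes values in $\mathbb R^3$. Differentiating the first equation in (1) and using the second gives $\omega k-k\omega=|\gamma'|\,i$. Therefore
$$
\omega=vj+wk,\qquad v=\tfrac12|\gamma'|>0, \tag{4}
$$
for some real function $w$.

**Lemma 3.** *The set $D$ meets the arc $J=\{e^{uk}:\pi/2\le u\le\pi\}$, which joins $k$ to $-1$.*

*Proof.* Since $\gamma$ is periodic and locally injective, we can choose $a<b$ with $\gamma(a)=\gamma(b)$ and $b-a$ minimal. Then $\gamma$ is injective on $[a,b)$.

Project stereographically from a point $p$ not on $\gamma$. Let $X$ be the unit vector field on $S^2\setminus\{p\}$ that corresponds to a fixed direction in the plane. As $S^2\setminus\{p\}$ is simply connected, $X$ lifts to a continuous map $\sigma:S^2\setminus\{p\}\to S^3$ with
$$
\sigma(x)k\sigma(x)^{-1}=x,\qquad \sigma(x)i\sigma(x)^{-1}=X(x).
$$
Let $\varphi(s)$ be a continuous choice of the oriented angle from $X(\gamma(s))$ to $\gamma'(s)$. By (3), the curve $\sigma(\gamma(s))\,e^{\varphi(s)k/2}$ satisfies (1), so it equals $c$ or $-c$. Hence
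$$
c(a)^{-1}c(b)=e^{\tau k/2},\qquad \tau=\varphi(b)-\varphi(a).
$$

Stereographic projection is conformal, so $\tau$ is, up to sign, the total turning of the projected loop. If $\tau$ is an odd multiple of $\pi$, then $\cos(\tau/2)=0$. Otherwise the Umlaufsatz gives $\pi<|\tau|<3\pi$, so $\cos(\tau/2)<0$. Thus one of the two points $e^{\pm\tau k/2}\in D$ lies on $J$. $\square$

**Lemma 4.** *Every path in $S^3$ from $k$ to $-1$ meets $D$.*

*Proof.* Suppose not. Then the endpoints of $J$ lie in the same component of the open set $S^3\setminus D$. We can therefore extend $J$ to a smooth loop $\lambda:\mathbb R/2\pi\mathbb Z\to S^3$ such that

- $\lambda(u)=e^{uk}$ for $\pi/2\le u\le\pi$, and
- $\lambda(u)\in D$ only if $\pi/2<u<\pi$.

On the $3$-torus $(\mathbb R/2l\mathbb Z)^2\times\mathbb R/2\pi\mathbb Z$, define
$$
F(s,t,u)=c(s)\,\lambda(u)\,c(t)^{-1}\in S^3 .
$$
The loop $\lambda$ is contractible in $S^3$. So $F$ is homotopic to a smooth map that does not depend on $u$, and $\deg F=0$.

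We now compute the degree at the value $1$. We have $F(s,t,u)=1$ exactly when $\lambda(u)=c(s)^{-1}c(t)$. Such points exist by Lemma 3. At each of them, $\pi/2<u<\pi$ and $c(t)=c(s)e^{uk}$. Writing $q=c(s)$, we find there
$$
F_s=q\,\omega(s)\,q^{-1},\qquad
F_t=-q\,e^{uk}\omega(t)e^{-uk}\,q^{-1},\qquad
F_u=q\,k\,q^{-1}.
$$
Conjugation by $q$ is a rotation of $T_1S^3=\mathbb R^3$. By (3) and (4), the Jacobian in the basis $i,j,k$ is therefore
$$
\det\begin{pmatrix}
0& v(s)& w(s)\\
v(t)\sin2u& -v(t)\cos2u& -w(t)\\
0&0&1
\end{pmatrix}
=-v(s)\,v(t)\sin 2u>0 .
$$
So $1$ is a regular value, its preimage is nonempty, and every point of the preimage counts positively. Hence $\deg F>0$, a contradiction. $\square$

**Proof of Theorem 1.** Let $D_1,D_2$ be the difference sets of $\gamma_1,\gamma_2$. We claim that
$$
D_1\cap(-D_2)\neq\emptyset. \tag{5}
$$
The claim is symmetric in the two indices, so we may assume that $\operatorname{dist}(k,D_2)\le\operatorname{dist}(k,D_1)$. The isometry $x\mapsto-x^{-1}$ fixes $k$ and maps $D_2$ onto $-D_2$. Hence
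$$
\operatorname{dist}(k,-D_2)\le\operatorname{dist}(k,D_1). \tag{6}
$$

Travel from $k$ along a shortest geodesic to the set $-D_2$, and then continue inside $-D_2$ to the point $-1$. By Lemma 4, this path meets $D_1$. By (6), it cannot do so before it reaches $-D_2$. This proves (5).

Thus there are $s_1,t_1,s_2,t_2$ with $c_1(s_1)^{-1}c_1(t_1)=-c_2(s_2)^{-1}c_2(t_2)$, that is,
$$
c_1(t_1)\,c_2(t_2)^{-1}=-c_1(s_1)\,c_2(s_2)^{-1}.
$$
By (2), $f_{\gamma_1,\gamma_2}(t_1,t_2)=-f_{\gamma_1,\gamma_2}(s_1,s_2)$. $\square$

## 3. Remarks

**Comparison with [EKU].** The original proof imports three results from [KU]: a criterion for diameter $\pi$ in terms of bi-tangents, a strong form of Jackson's lemma on inscribed osculating circles, and a comparison lemma for arcs of curvature greater than $\mu$. It then constructs a doubly tangent circle for each shell and estimates the angle between the contact points. After two further lemmas on tangent circles, it slides one shell inside the other.

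None of these steps is needed here. Lemmas 3 and 4 treat one curve at a time, and the two curves are compared only through their numbers $\operatorname{dist}(k,D_n)$. No perturbation is needed either, because the determinant in Lemma 4 gives transversality as well as the sign.

**Comparison with [R].** The diameter theorem of [R] is stated for immersed tori, whereas Theorem 1 also covers pairs of curves whose curvature ranges overlap. I have had access only to the abstract of [R] and parts of its introduction. I therefore cannot compare the two proofs step by step, or exclude an overlap in method.

**Where regularity is used.** The geodesic curvature of $\gamma$ is $w/v$, and $w$ drops out of the determinant. What matters is that $v$ keeps its sign, which fails for curves with cusps. This is consistent with the example in [KU] of a flat torus, realized as a wave front, whose diameter is less than $\pi$.

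**Linking numbers.** For $g\notin D$, the closed curves $c$ and $cg$ are disjoint. Lemma 4 reflects the fact that, as $g$ runs along $J$, their linking number always jumps in the same direction. Linking numbers of such lifts were used earlier by Kitagawa [K2] for embedded flat tori, and by Arnold [A] for plane curves and fronts.
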